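\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{definition}
\numberwithin{equation}{section}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\RR}{\mathbf{R}}
\renewcommand{\SS}{\mathbf{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\epsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{The rigidity radius of shrinking cylinders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Colding, Ilmanen and Minicozzi proved that a shrinker of bounded entropy which is mean convex, with bounded curvature, on a large ball is a round cylinder. We remove both bounds in every dimension and find the asymptotically sharp radius. Mean convexity on the ball of radius $\sqrt{2n}+C\sqrt{\log n}$ is enough, with $C$ universal, while radius $\sqrt{2n}-C$ is not.

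Mean convexity can be weakened to an eigenvalue bound for the stability operator, and a small singular set can be allowed. In this form the order $\sqrt{\log n}$ of the second term is also optimal.
\end{abstract}

\maketitle

\section{Introduction}

Singularities of mean curvature flow are modeled on \emph{shrinkers}, the hypersurfaces $\Sigma^n\subset\RR^{n+1}$ with $H=\frac12\ip{x,\nn}$. The basic examples are the generalized cylinders $\SS^k\times\RR^{n-k}$, where $\SS^k$ has center $0$ and radius $\sqrt{2k}$, and $k=0$ gives a hyperplane. By \cite{H1}, \cite{H2} and \cite{CM1}, no other complete embedded shrinker with polynomial volume growth has $H\ge0$.

Colding, Ilmanen and Minicozzi \cite{CIM} localized this. They showed that a shrinker with entropy at most $\lambda_0$, which is smooth with $H\ge0$ and $|A|\le C$ in $B_R$, is a generalized cylinder once $R\ge R(n,\lambda_0,C)$. Guang and Zhu \cite{GZ1} removed the curvature bound when $n\le6$, and in all dimensions when $H\geq\delta>0$, with $R$ then depending on $\delta$. Both results keep the entropy bound, and both use compactness arguments that give no estimate for $R$. Other proofs that cylinders are isolated are in \cite{Z2}, \cite{G} and \cite{BL}.

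Throughout, $n\ge2$ and a shrinker is a nonzero integral $n$-varifold in $\RR^{n+1}$ that is stationary for Gaussian area. We use the same letter for its support. Smooth means smooth, embedded and of multiplicity one. Our main result is the following.

\begin{Thm}\label{t:main}
There is a universal constant $C_0$ with the following property. Let
\[
R=\sqrt{2n}+C_0\sqrt{\log n}\,.
\]
If a shrinker $\Sigma^n\subset\RR^{n+1}$ is smooth in $B_R$ and has $H\ge0$ on $B_R\cap\Sigma$, then $\Sigma$ is a generalized cylinder.
\end{Thm}

There is no bound on curvature, entropy or dimension, and $\Sigma$ may be singular outside $B_R$.

\subsection{Rigidity without mean convexity}

The mean curvature satisfies $LH=H$, where
\[
L=\cL+|A|^2+\tfrac12,\qquad \cL=\Delta-\tfrac12\nabla_{x^T}.
\]
So $H>0$ forces $L\le1$ as a quadratic form. This is all that the proof uses. Let $\mu$ be the area measure of $\Sigma$ multiplied by $(4\pi)^{-n/2}\e^{-|x|^2/4}$.

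\begin{Thm}\label{t:spec}
There is a universal constant $C_0$ with the following property. Let $R=\sqrt{2n}+C_0\sqrt{\log n}$, let $\Sigma$ be a shrinker, and let $\Sigma^\circ$ be the set of smooth points of $B_R\cap\Sigma$. Suppose that $(B_R\cap\Sigma)\setminus\Sigma^\circ$ has zero $(n-4)$-dimensional Hausdorff measure (is empty, if $n\le4$) and that
\begin{equation}\tag{$\dagger$}
\int\phi\,L\phi\,d\mu\le\left(1+n^{-C_0}\right)\int\phi^2\,d\mu\qquad\text{for all }\phi\in C_c^\infty(\Sigma^\circ).
\end{equation}
Then $\Sigma$ is a generalized cylinder.
\end{Thm}

In \cite{CM1}, and in \cite{Z1} for singular shrinkers, the top of the spectrum of $L$ is shown to exceed $1$ on a shrinker whose mean curvature changes sign. Theorem \ref{t:spec} gives a uniform gap, which is already visible in $B_R$.

Since $L\ip{e,\nn}=\frac12\ip{e,\nn}$ for a constant vector $e$, the theorem also shows that a shrinker which is smooth with $\ip{e,\nn}>0$ in $B_R$ is a hyperplane. This was known under an entropy bound, when $n\le6$ or $\ip{e,\nn}\ge\delta>0$; see \cite{GZ2} and \cite{GZ1}.

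\subsection{Sharpness}

\begin{Thm}\label{t:sharp}\hfill
\begin{enumerate}
\item There is a universal $C$ so that, for every $n$, Angenent's torus is disjoint from $B_{\sqrt{2n}-C}$.
\item For large $n$, Theorem \ref{t:spec} is false for $R=\sqrt{2n}+\sqrt{\log n}$. It is false for every $R$ if $n^{-C_0}$ is replaced by $2/n$.
\end{enumerate}
\end{Thm}

Thus Theorem \ref{t:spec} is optimal up to the value of $C_0$, and the best radius in Theorem \ref{t:main} lies between $\sqrt{2n}-C$ and $\sqrt{2n}+C_0\sqrt{\log n}$. We do not know whether the term $\sqrt{\log n}$ is needed in Theorem \ref{t:main}, and we do not compute $C_0$.

\subsection{Outline of proof}

All but a fraction $\e^{-s^2/4}$ of the Gaussian area lies in $B_{\sqrt{2n}+s}$. When $s$ is a large multiple of $\sqrt{\log n}$, cutting off there costs a large negative power of $n$. We therefore need a proof in which every other constant is polynomial in $n$. We use no compactness theorem, $\eps$-regularity theorem or pointwise curvature estimate.

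The first half shows that $(\dagger)$ makes $\Sigma$ close to a cylinder in $L^2$. The tool is the curvature of the largest balls touching $\Sigma$, studied for flows by Andrews \cite{A}, Andrews--Langford--McCoy \cite{ALM} and Brendle \cite{B1}. We add a term to Brendle's differential inequality that detects nearby sheets. A tube estimate of Heintze--Karcher type then shows that the entropy is less than two, which yields a Poincar\'e inequality. (The inscribed radius is also combined with a volume estimate in \cite{N}, for a different problem.)

The second half shows that such a shrinker is a cylinder. We divide a defining function of the cylinder by its $L^2$ norm and show that the quotient is close to a Jacobi field. This uses a non-concentration estimate in the spirit of \cite{SWX}, \cite{G} and \cite{FH}. The Jacobi field is then excluded by an exact identity, which is a form of the second order obstruction in \cite{CM2} and \cite{Z2}.

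\section{Notation and background}

Integrals and the norms $\|\cdot\|_p$ are taken with respect to $\mu$ unless stated otherwise, and $\lambda=\mu(\RR^{n+1})$. We write $D$ for the Euclidean derivative and $\nabla$ for the tangential one. Stationarity means that
\begin{equation}\label{e:stat}
\int\left(\dv_\Sigma X-\tfrac12\ip{x,X}\right)=0
\end{equation}
for compactly supported vector fields $X$. For $f\in C^2(\RR^{n+1})$ put $\cL f=\tr_{T_x\Sigma}D^2f-\frac12\ip{x,Df}$. This is defined $\mu$-almost everywhere and agrees with the earlier definition at smooth points. By \eqref{e:stat}, $\int g\,\cL f=-\int\ip{\nabla f,\nabla g}$ when $g$ has compact support.

At smooth points $A=\nabla\nn$, with Hilbert--Schmidt norm $|A|$ and operator norm $\|A\|$. We have $LA=A$ and $LH=H$ by \cite{CM1}. Differentiating the shrinker equation gives
\begin{equation}\label{e:dH}
2\nabla H=Ax^T,\qquad 2\nabla^2H=\nabla_{x^T}A+A-2HA^2.
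\end{equation}
The normal $\nn$ is only chosen locally, so no orientation is needed.

\begin{Lem}[cf.\ \cite{DX}, \cite{CZ}]\label{l:tail}
We have $\lambda<\infty$ and $\mu(\{|x|\ge\sqrt{2n}+s\})\le\lambda\,\e^{-s^2/4}$ for $s\ge0$.
\end{Lem}

\begin{proof}
Take $X=\chi(|x|)\e^{b|x|^2}x$ in \eqref{e:stat}, where $0\le b<1/4$ and $\chi$ is a nonincreasing cutoff. This gives $\int\chi\,\e^{b|x|^2}\big((1-4b)|x|^2-2n\big)\le0$. Letting $\chi\uparrow1$, we see that $I(b)=\int\e^{b|x|^2}$ is finite and $(1-4b)I'\le2nI$. Hence $I(b)\le\lambda(1-4b)^{-n/2}$. Now use Markov's inequality with $1-4b=(1+s/\sqrt{2n})^{-2}$.
\end{proof}

In particular we may integrate by parts with functions of polynomial growth. Let $F_{x_0,\tau}$ be the area measure weighted by $(4\pi\tau)^{-n/2}\e^{-|x-x_0|^2/4\tau}$. Huisken's monotonicity formula gives $F_{x_0,\tau}(\Sigma)\le\lambda$ for all $x_0$ and $\tau$, so $\lambda$ is the entropy; see \cite[Section 7]{CM1} and \cite{CIM}.

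\subsection{A mean value inequality}

For $t>0$ put $a=\e^{-t/2}$ and $\tau=1-a^2$, and define
\[
p_t(x,y)=\tau^{-n/2}\exp\frac{2a\ip{x,y}-a^2|x|^2-a^2|y|^2}{4\tau},\qquad
G_tf(x)=\int f(y)\,p_t(x,y)\,d\mu(y).
\]
The kernel is symmetric, and $p_t(x,\cdot)\,\mu=F_{ax,\tau}$. Thus $G_t1\le\lambda$ on $\RR^{n+1}$. Using $F_{ax,(1+1/n)\tau}(\Sigma)\le\lambda$, we get
\begin{equation}\label{e:mom}
\int|y-ax|^q\,p_t(x,y)\,d\mu(y)\le C_q\,\lambda\,(n\tau)^{q/2}.
\end{equation}
If $R\ge\sqrt{2n}$ and $\e^{t/2}=(R+|x|)^2$, then $p_t(x,y)\le2\e^{|y|/R}$. For this $t$, Lemma \ref{l:tail} gives
\begin{equation}\label{e:long}
|G_tf(x)|\le C\,\lambda^{1/2}\,\|f\|_2 .
\end{equation}

The next lemma is the weighted form of Huisken's formula; cf.\ \cite{E}.

\begin{Lem}\label{l:mv}
Let $f$, $Df$ and $D^2f$ have polynomial growth. If $f\ge0$ and $\cL f\ge-bf-g$ on $\Sigma$, where $g\ge0$, then for $x\in\Sigma$
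\[
f(x)\le\e^{bt}G_tf(x)+\int_0^t\e^{bs}G_sg(x)\,ds .
\]
In particular $G_t1\ge1$ on $\Sigma$.
\end{Lem}

\begin{proof}
In the $y$ variable, $(\partial_t-\cL)p_t=\ip{D\log p_t,\nn}^2p_t\ge0$. Hence $\partial_tG_tf\ge G_t\cL f$. As $t\to0$, $G_tf(x)$ tends to $f(x)$ times the density of $\Sigma$ at $x$, which is at least one.
\end{proof}

\section{Key ingredients}\label{s:key}

Suppose that Theorem \ref{t:spec} is false. For each integer $j\geq1$ there is then a counterexample $\Sigma_j$ with $C_0=j$, in some dimension $n_j$. We drop the index and write
\[
s=j\sqrt{\log n},\qquad R=\sqrt{2n}+s,\qquad\zeta=n^{-j}.
\]
Note that $R\to\infty$ and $2n\le R^2$. All assertions below are for large $j$, and constants $C$ do not depend on $j$.

A sequence of numbers is \emph{negligible} if it is $O(R^{-p})$ for every $p$. We write $\alpha\approx\beta$ if $\alpha-\beta$ is negligible. Positive powers of a negligible sequence, and its products with powers of $R$ or $n$, are negligible. Since $R\le(j+2)\sqrt n$, both $\zeta$ and $\e^{-s^2/16}$ are negligible.

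A sequence of functions is \emph{moderate} if it is bounded by $(R+|x|)^C$ for some $C$. By Lemma \ref{l:tail}, moderate functions have integral at most $\lambda R^C$.

Given $0\le k\le n$, write $x=(y,z)\in\RR^{k+1}\times\RR^{n-k}$ and set
\[
w=|y|^2-2k\quad\text{if }k\ge1,\qquad w=y\quad\text{if }k=0.
\]
The zero set of $w$ is the cylinder $\cC=\SS^k\times\RR^{n-k}$.

\begin{Pro}\label{p:close}
The counterexamples have the following properties.
\begin{enumerate}
\item[(a)] $\lambda\le1.9$.
\item[(b)] There is a negligible $\eps$ so that $\int(G_t1-1)\le8t+\eps$ for $0<t\le1/4$.
\item[(c)] After a rotation, $\|w\|_2$ is negligible for some $k=k_j$.
\end{enumerate}
\end{Pro}

\begin{Pro}\label{p:iso}
If a sequence of shrinkers satisfies (a), (b) and (c), then for large $j$ each is contained in a rotation of $\cC$.
\end{Pro}

These are proved in Sections \ref{s:close} and \ref{s:iso}.

\begin{proof}[Proof of Theorem \ref{t:spec}]
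By the constancy theorem \cite[\S41]{Si}, a shrinker contained in a generalized cylinder is that cylinder with constant multiplicity. For our $\Sigma$ the multiplicity is one, since $\mu(\Sigma^\circ)>0$ by Lemma \ref{l:tail}. So the two propositions give a contradiction.
\end{proof}

The same reasoning shows that a counterexample lies in no hyperplane. Indeed, linear functions $\ell$ satisfy $\cL\ell=-\ell/2$ and so have mean zero; the hyperplane would therefore pass through $0$.

\begin{proof}[Proof of Theorem \ref{t:main}]
On each component of $B_R\cap\Sigma$, the strong maximum principle gives $H>0$ or $H\equiv0$. In the first case $H$ is a positive solution of $LH=H$, which implies $(\dagger)$ on that component. In the second, $x$ is tangent to the component. It is then a cone that is smooth at its vertex, so $A=0$ and $(\dagger)$ again holds. Now apply Theorem \ref{t:spec}.
\end{proof}

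\section{Touching balls}

In this section $\Sigma$ is any shrinker that lies in no hyperplane. At a smooth point $x$ define
\begin{equation}\label{e:K}
K(x)=\sup_{y\in\Sigma\setminus\{x\}}\frac{2\,|\ip{x-y,\nn(x)}|}{|x-y|^2}.
\end{equation}
Then $0<K<\infty$ and $K\ge\|A\|$. The two open balls of radius $1/K(x)$ tangent to $\Sigma$ at $x$ are disjoint from $\Sigma$.

The function $K$ is locally semiconvex. To see this, parametrize $\Sigma$ near $x$ as a graph $X$. At the pair $X(p)$, $X(p+t\omega)$, the signed quotient in \eqref{e:K} is smooth in $(p,t,\omega)$ up to $t=0$, by Taylor's formula. For $y$ away from $x$ it is smooth in $x$ with uniform bounds. So $K$ is locally a supremum of functions that are uniformly bounded in $C^2$. It follows that $\psi=\log K$ is twice differentiable almost everywhere, and that the distribution $\cL\psi$ is at least its pointwise value.

\subsection{A differential inequality}

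The point $y$ in \eqref{e:K} may be singular, so we use the following maximum principle; cf.\ \cite{SW}.

\begin{Lem}\label{l:mp}
Let $\Phi$ be $C^2$ near $y\in\Sigma$, with $\Phi\ge0$ on $\Sigma$ and $\Phi(y)=0$. If $e=D\Phi(y)$ is a unit vector, then $\tr_{e^\perp}D^2\Phi(y)\ge\frac12\ip{y,e}$.
\end{Lem}

\begin{proof}
Suppose not, and put $\Psi=\Phi-M\Phi^2+|x-y|^4$ with $M$ large. Near $y$ we have $\tr_TD^2\Psi<\frac12\ip{x,D\Psi}$ for every $n$-plane $T$, and $\Psi\ge|x-y|^4$ on $\Sigma$. For small $\delta>0$, the function $f=(\delta-\Psi)_+^3$ has compact support in this part of $\Sigma$ and $\int\cL f>0$. This contradicts \eqref{e:stat}.
\end{proof}

Set $\theta=(K-\|A\|)/(K+\|A\|)$ and define $\Gamma$ almost everywhere by
\begin{equation}\label{e:Gamma}
\cL\psi+|A|^2-\tfrac12=\theta|\nabla\psi|^2+\Gamma .
\end{equation}
That $\Gamma\ge0$ is essentially the shrinker case of Brendle's inequality \cite{B1}. We also need a lower bound for $\Gamma$.

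\begin{Pro}\label{p:K}
Wherever $K$ is twice differentiable, $\Gamma\ge0$. If moreover $K>\|A\|$ at the point, then there is a number $\Lambda\ge0$ with
\[
\Gamma\ge\frac{\Lambda^2}{4n+2\Lambda/K},\qquad
\Lambda\ge2|H|-\frac1K-\Big(|x|+\frac1K\Big)\frac{|\nabla\psi|}{K-\|A\|}.
\]
\end{Pro}

\begin{proof}
Let $e_i$ be principal directions at $x$, with curvatures $\kappa_i$.

\emph{Case 1: $K>\|A\|$.} The supremum is attained at some $y\ne x$. Put $d=x-y$ and $d_i=\ip{d,e_i}$, and choose $\nn$ so that $\ip{d,\nn}=K|d|^2/2$. The function
\[
Z(x',y')=\tfrac12K(x')|x'-y'|^2-\ip{x'-y',\nn(x')}
\]
is nonnegative for $x',y'\in\Sigma$ and vanishes at $(x,y)$. Its $x'$ derivative gives
\begin{equation}\label{e:first}
\nabla_iK=-2(K-\kappa_i)\,d_i/|d|^2 .
\end{equation}
Its $y'$ derivative is $\nn'=\nn-Kd$, which is the reflection of $\nn$ across $d^\perp$. The reflections $e_i'$ of the $e_i$ are an orthonormal basis of $(\nn')^\perp$. Put $H'=\frac12\ip{y,\nn'}$.

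For $\alpha\in\RR$, apply Lemma \ref{l:mp} to
\[
\Phi(y')=Z\Big(\exp_x\big(\alpha\textstyle\sum_i\ip{y'-y,e_i'}e_i\big),\,y'\Big).
\]
To make $\Phi$ smooth, replace $K$ by its second order Taylor polynomial plus $\delta\operatorname{dist}^2(\cdot,x)$, and afterwards let $\delta\to0$. We obtain
\begin{equation}\label{e:quad}
a\alpha^2-2b\alpha+c\ge0\quad\text{for all }\alpha,
\end{equation}
where $b=nK-H$, $c=nK-H'$ and
\[
a=\tfrac12|d|^2\Delta K+2\ip{\nabla K,d}+b-KH\ip{d,\nn}-\ip{d,\nabla H}+|A|^2\ip{d,\nn}.
\]
Here $a=\Delta_{x'}Z$, computed from $\Delta x=-H\nn$ and $\Delta\nn=\nabla H-|A|^2\nn$. The mixed derivative of $Z$ in the directions $e_i$ and $e_i'$ is $d_i\nabla_iK-(K-\kappa_i)(1-2d_i^2/|d|^2)$. By \eqref{e:first} this equals $-(K-\kappa_i)$, which accounts for $b$.

Expanding the definition of $H'$ gives
\[
H'-H=\tfrac12\ip{d,\nn}-\tfrac12K\ip{x^T,d}-KH\ip{d,\nn}.
\]
By \eqref{e:dH} and \eqref{e:first}, $\frac12K\ip{x^T,d}-\ip{d,\nabla H}=-\frac14|d|^2\ip{x,\nabla K}$. Therefore
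\[
a-2b+c=\tfrac12|d|^2\left(\cL K+(|A|^2-\tfrac12)K\right)+2\ip{\nabla K,d}.
\]
Again by \eqref{e:first}, $2\ip{\nabla K,d}\le-|d|^2|\nabla K|^2/(K+\|A\|)$. Hence $a-2b+c\le\frac12K|d|^2\,\Gamma$.

Since $b>0$, \eqref{e:quad} gives $c>0$ and $a\ge b^2/c$. So $a-2b+c\ge\Lambda^2/c$, where $\Lambda=|b-c|=|H'-H|$. Now $|d|\le2/K$ and $c\le2nK+\Lambda$, and the first inequality follows.

For the second, put $\xi=\nn+\nn'$. Then $|\xi|^2=4-K^2|d|^2=4|d^T|^2/|d|^2$, and
\[
H'-H=\frac1K-2H+\frac12\ip{x,\xi}-\frac{|\xi|^2}{4K}.
\]
We have $|\xi|\le2$, and \eqref{e:first} gives $|\xi|\le2|\nabla\psi|/(K-\|A\|)$. This proves the bound for $\Lambda$.

\emph{Case 2: $K=\|A\|$.} Choose $\nn$ and order the $e_i$ so that $K=\kappa_n$. The tensor $B=Kg-A$ is nonnegative near $x$, and $B(e_n,\cdot)=0$ at $x$. Hence $\nabla K=\nabla A_{nn}$ at $x$. Along the geodesic $\gamma$ with $\gamma'(0)=e_n$,
\[
0\le Z(x,\gamma(t))=-\tfrac16t^3\,\nabla_nA_{nn}+O(t^4),
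\]
so $\nabla_nK=0$. Extend $e_n$ to a vector field $Y$ with $\nabla_iY=\delta_{in}\nabla K/(2K)$ at $x$. The function $B(Y,Y)$ has a minimum at $x$. The Codazzi equation and $B\le2Kg$ give
\[
0\le\Delta\big(B(Y,Y)\big)\le\Delta K-(\Delta A)_{nn}-2|\nabla K|^2/K+|\nabla K|^2/K.
\]
Together with $LA=A$, this says that $\cL\psi+|A|^2-\frac12\ge0$. As $\theta=0$, we are done.
\end{proof}

\subsection{A tube estimate}

\begin{Lem}\label{l:tube}
Let $\cG$ be a Borel set of smooth points at which $K\le1/\sigma$ and $|A|\le1/\sigma$. Then for all $x_0$ and $\tau$,
\[
F_{x_0,\tau}(\cG)\cdot\max\Big\{1-\frac{2\tau}{\sigma^2},\ \frac\sigma4\sqrt{\frac\pi\tau}\,\e^{-\sigma^2/16\tau}\Big\}\le1 .
\]
\end{Lem}

\begin{proof}
For $x\in\cG$ and $|t|<\sigma$, the unique point of $\Sigma$ nearest to $x+t\nn$ is $x$. So these normal segments are disjoint. The normal exponential map has Jacobian $\prod(1+t\kappa_i)$. Integrate the probability density $(4\pi\tau)^{-(n+1)/2}\e^{-|x-x_0|^2/4\tau}$ over the segments, and bound the average of the contributions of $t$ and $-t$ below by their geometric mean. Since $\prod(1-t^2\kappa_i^2)\ge1-t^2/\sigma^2$, this gives
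\[
1\ge F_{x_0,\tau}(\cG)\,(4\pi\tau)^{-1/2}\int_{-\sigma}^\sigma(1-t^2/\sigma^2)^{1/2}\,\e^{-t^2/4\tau}\,dt .
\]
The first bound follows from $(1-t^2/\sigma^2)_+^{1/2}\ge1-t^2/\sigma^2$. The second follows from Jensen's inequality for the semicircle weight, which has mass $\pi\sigma/2$ and variance $\sigma^2/4$.
\end{proof}

\section{Proof of Proposition \ref{p:close}}\label{s:close}

Put $V=|A|^2-\frac12$. Until $\lambda$ has been bounded we must measure sizes relative to it. We call a function or tensor $X$ \emph{small} if $\lambda^{-1}\int|X|^2$ is negligible.

\subsection{Consequences of Simons' equation}

By $(\dagger)$ there is a smooth function $u$ on $\Sigma^\circ$ with
\begin{equation}\label{e:u}
\cL u+|\nabla u|^2=\zeta'-V,
\end{equation}
where $\zeta'$ is locally constant and $0\le\zeta'\le\zeta$. On a noncompact component, take $\zeta'=\zeta$ and let $\e^u$ be the positive solution given by the exhaustion argument of \cite{FS}, which does not use completeness. On a closed component, let $\e^u$ be the first eigenfunction; there $\zeta'\ge0$ because $LH=H$ and $H\not\equiv0$.

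For a Lipschitz function or tensor $f$ with compact support in $\Sigma^\circ$, \eqref{e:u} gives
\begin{equation}\label{e:ground}
\int|\nabla f|^2-(V-\zeta')|f|^2=\int|\nabla f-\nabla u\otimes f|^2 .
\end{equation}
Let $T=\nabla A-\nabla u\otimes A$. Taking $f=\phi$, and then $f=\phi A$ with $\cL A=-VA$, we get
\begin{align}
\int\phi^2\left(|A|^2+|\nabla u|^2\right)&\le4\int\phi^2+|\nabla\phi|^2,\label{e:L2}\\
\int\phi^2|T|^2&\le4\int|A|^2\left(|\nabla\phi|^2+\zeta\phi^2\right).\label{e:T}
\end{align}

The Codazzi equation says that $u_kA_{ij}-u_iA_{kj}=T_{ikj}-T_{kij}$. Its norm gives $|A|^2|\nabla u|^2-|A\nabla u|^2\le2|T|^2$, and its trace gives $|A\nabla u-H\nabla u|\le2\sqrt n\,|T|$. Since $|H|\le R$ on $\Sigma^\circ$,
\begin{equation}\label{e:kato}
|\nabla A|\le|T|+|A||\nabla u|\le4\sqrt n\,|T|+R\,|\nabla u| .
\end{equation}

We next cut off the singular set, in the manner of \cite{SSY} and \cite{Z1}. In this paragraph $j$ is fixed. Take $f=|A|\phi^2$ in \eqref{e:ground}, use \eqref{e:L2}--\eqref{e:kato} with $\phi^2$ in place of $\phi$, and apply Young's inequality. The result is
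\[
\int|A|^4\phi^4\le C(n,R)\int\phi^4+|\nabla\phi|^4 .
\]
The hypothesis on the singular set and the Euclidean area growth provide Lipschitz functions $0\le\chi_i\le1$ that vanish near the singular set in $\overline B_{R-1/2}$, with $\mu(\{\chi_i\ne1\})\to0$ and $\int|\nabla\chi_i|^4\to0$. Hence $|A|\in L^4(B_{R-1}\cap\Sigma)$, and so $\int_{B_{R-1}}(1+|A|^2)|\nabla\chi_i|^2\to0$. In particular, \eqref{e:L2} holds for all Lipschitz $\phi$ supported in $\overline B_{R-1}$.

Apply \eqref{e:L2} to a radial function that is supported in $\overline B_{R-1}\setminus B_{R-4}$ and equals one on $B_{R-2}\setminus B_{R-3}$. By Lemma \ref{l:tail}, the integral of $1+|A|^2$ over the latter shell is at most $C\lambda\e^{-(s-4)^2/4}$. Multiply a radial cutoff between $B_{R-3}$ and $B_{R-2}$ by $\chi_i$, with $i$ large. This gives a Lipschitz function $0\le\phi\le1$, with compact support in $\Sigma^\circ$, such that
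\begin{equation}\label{e:phi}
(1+|A|)\nabla\phi\quad\text{and}\quad1_{\{\phi\ne1\}}\quad\text{are small.}
\end{equation}
We fix this $\phi$. By \eqref{e:L2} and \eqref{e:T}, $\phi T$ is small.

\subsection{The curvature at most points}

Let $h=K/(1+K)$ and $f=h\phi$, so that $\nabla h=h(1-h)\nabla\psi$. Multiply \eqref{e:Gamma} by $f^2$, integrate by parts and use \eqref{e:ground}:
\[
\int f^2(\theta|\nabla\psi|^2+\Gamma)+2f\ip{\nabla f,\nabla\psi}\le\int Vf^2\le\int|\nabla f|^2-|\nabla f-f\nabla u|^2+\zeta f^2 .
\]
Expanding $\nabla f$ and setting $\Theta=\theta+1-h^2$, this becomes
\[
\int f^2(\Theta|\nabla\psi|^2+\Gamma)+|\nabla f-f\nabla u|^2\le\int h^2|\nabla\phi|^2-2h^2f\ip{\nabla\phi,\nabla\psi}+\zeta f^2 .
\]
If $K\ge2\|A\|$, then $\Theta\ge\theta\ge1/3$. Otherwise $\Theta\ge1-h\ge1/(1+2|A|)$. The cross term is therefore at most $\frac12f^2\Theta|\nabla\psi|^2+2(3+2|A|)|\nabla\phi|^2$. We also have $\phi^2|\nabla h|^2\le f^2\Theta|\nabla\psi|^2$. Using \eqref{e:phi} and \eqref{e:kato}, we conclude that
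\begin{equation}\label{e:small}
f\,(\theta|\nabla\psi|^2+\Gamma)^{1/2},\quad\nabla f,\quad f\nabla u,\quad f\nabla A\quad\text{are small.}
\end{equation}

Let $\beta=\min\{V,1\}$, so that $|\beta|\le1$, $|\nabla\beta|\le3|\nabla A|$ and $\beta V\ge\beta^2$. Multiplying \eqref{e:u} by $f^2\beta$ gives
\[
\int f^2\beta V=\int\ip{\nabla u,2f\beta\nabla f+f^2\nabla\beta}+f^2\beta\,(\zeta'-|\nabla u|^2).
\]
By \eqref{e:small}, $f\beta$ is small.

Fix a Lipschitz function $0\le\rho\le1$ that is supported in $[\frac14,1]$ and equals one near $\frac12$. Put $\chi=\phi\,\rho(|A|^2)$ and $S=A-2HA^2$. Where $\frac14\le|A|^2\le1$, we have $h\ge1/(1+2\sqrt n)$, $|S|\le R^C$ and $|\nabla S|\le R^C|\nabla A|$. So $\chi\nabla A$ and $\nabla\chi$ are small. Pair the second identity in \eqref{e:dH} with $\chi^2S$ and integrate the term $\nabla^2H$ by parts. This gives
\[
\int\chi^2|S|^2\le R^C\int\chi|\nabla A|\left(\chi+|\nabla\chi|+\chi|\nabla A|\right),
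\]
so $\chi S$ is small.

By Chebyshev's inequality, there are a negligible $\eta>0$ and a set $\cG\subset\{\phi=1\}$, with $\mu(\Sigma\setminus\cG)\le\eta\lambda$, on which $K$ is twice differentiable and $f\beta$, $\chi S$ and the functions in \eqref{e:small} are at most $\eta^3$. According to whether or not $h\le\eta/2$, each point of $\cG$ is of one of two types:
\begin{itemize}
\item \emph{Flat:} $K\le\eta$, and hence $\chi=0$.
\item \emph{Cylindrical:} $\chi=1$, and $|V|$, $|S|$, $|\nabla A|$ and $\theta|\nabla\psi|^2+\Gamma$ are at most $\eta$.
\end{itemize}

Consider a cylindrical point. Each principal curvature satisfies $|\kappa_i|\le\sqrt\eta$ or $|1-2H\kappa_i|\le\sqrt\eta$. Let $k$ be the number of them with $|\kappa_i|>\sqrt\eta$. Then $k\ge1$, since $|V|\le\eta$. Summing $2H\kappa_i$ gives
\begin{equation}\label{e:Hk}
|2H^2-k|\le nR\sqrt\eta .
\end{equation}
We claim that
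\begin{equation}\label{e:Kbound}
K\le2^{-1/2}+\delta,\qquad\text{where }\delta=\eta^{1/8}.
\end{equation}
If not, then $K-\|A\|\ge\delta/2$ and $\theta\ge\delta/4$, so $|\nabla\psi|\le2\delta^{7/2}$. Also $1/K\le\sqrt2-\delta$, while $2|H|\ge\sqrt2-\delta/4$ by \eqref{e:Hk}. Proposition \ref{p:K} gives $\Lambda\ge\delta/2$, and then $\Gamma\ge\delta^2/(20n)>\eta$. This contradiction proves \eqref{e:Kbound}.

\subsection{The entropy bound}

Lemma \ref{l:tube} now applies to $\cG$ with $1/\sigma=2^{-1/2}+\delta$. Take $x_0=0$ and $\tau=1$. Since $\sqrt{\pi/8}\,\e^{-1/8}>0.55$, we get $(1-\eta)\lambda\le1/0.55$. This proves (a).

The lemma also applies with $\sigma=1$, and gives $G_t1_{\cG}\le1+4t$ for $t\le1/4$. By symmetry of the kernel, $\int G_t1_{\Sigma\setminus\cG}\le\lambda\,\mu(\Sigma\setminus\cG)$. This proves (b).

\subsection{Finding the axis}

Brendle's logarithmic Sobolev inequality \cite{B2} says that, for a positive function $g$ on a closed $n$-dimensional Euclidean submanifold of any codimension, with its Gaussian measure,
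\[
\int g\log g-\int\frac{|\nabla g|^2}{g}-\int g\,\big|\vec H+\tfrac12x^\perp\big|^2\le\Big(\int g\Big)\log\int g .
\]
Every compact subset of $\Sigma^\circ$ has a neighborhood that is contained in a closed submanifold of $\RR^{n+2}$. By approximation, the inequality applies to $g=v^2$ for Lipschitz $v$ with compact support in $\Sigma^\circ$, and the third term then vanishes. Jensen's inequality gives
\begin{equation}\label{e:FK}
\int v^2\le80\int|\nabla v|^2\qquad\text{if }\mu(\{v\ne0\})\le0.95 .
\end{equation}

Regard $\Pi=2HA+\nn\otimes\nn$ as a symmetric matrix on $\RR^{n+1}$. Its derivative in the direction $e_i$ is
\[
2(\nabla_iH)A+2H\nabla_iA+Se_i\otimes\nn+\nn\otimes Se_i .
\]
Hence $\chi\Pi$ is bounded by $R^C$ and has small gradient. Let $g$ be an entry of $\chi\Pi$ and let $m$ be a median of $g$. By (a), we can apply \eqref{e:FK} to $\phi\,(g-m)_\pm$. It follows that $\chi\Pi$ differs from a constant matrix by a small function. After removing a set of negligible measure from $\cG$, the oscillation of $\chi\Pi$ on $\cG$ is negligible.

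At a flat point $\chi\Pi=0$. At a cylindrical point $\chi\Pi$ is negligibly close to an orthogonal projection of rank $k+1$. So all points of $\cG$ have the same type, and the same $k$ if they are cylindrical.

In the cylindrical case, rotate so that $\Pi$ is negligibly close on $\cG$ to the projection $x\mapsto y$. By \eqref{e:dH}, $\Pi x=4H\nabla H+2H\nn$. Thus $|y|^2\approx4H^2\approx2k$ uniformly on $\cG$. Since $w$ is moderate and $\mu(\Sigma\setminus\cG)$ is negligible, (c) follows.

In the flat case, fix $x_0\in\cG$ and let $w=\ip{x,\nn(x_0)}$. By \eqref{e:K}, $|w-w(x_0)|\le\eta|x-x_0|^2/2$ on all of $\Sigma$. As $w$ has mean zero, (c) holds with $k=0$.\qed

\section{Proof of Proposition \ref{p:iso}}\label{s:iso}

Rotate so that $E=\|w\|_2$ is as small as possible; it is still negligible. Suppose that $E>0$ along a subsequence. We may assume that $k=0$ for all $j$ or that $k\ge1$ for all $j$. Put $v=w/E$. Differentiating $E$ under rotations gives
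\begin{equation}\label{e:rot}
\int v\,y_iz_l=0\quad\text{if }k\ge1,\qquad\int v\,z_l=0\quad\text{if }k=0.
\end{equation}

\subsection{Non-concentration}

For $k=0$, set $\omega=\frac12$ and $\vartheta=|\nabla w|$. Then $(\cL+\omega)w=0$.

For $k\ge1$, set $\omega=1$, $r=|y|$ and $\vartheta^2=1-\ip{\nn,y/r}^2$, with $\vartheta=1$ where $r=0$. Let $\nn_z$ be the $z$ component of $\nn$. Then
\begin{equation}\label{e:w}
(\cL+1)w=2|\nn_z|^2,\qquad|\nn_z|\le\vartheta,\qquad|\nabla w|=2r\vartheta .
\end{equation}

In both cases
\begin{equation}\label{e:w2}
\cL w^2\ge2\vartheta^2-8w^2 .
\end{equation}
This is immediate for $k=0$. For $k\ge1$ we have $\cL w^2\ge-2w^2-4|w|\vartheta^2+8r^2\vartheta^2$. Use $r\ge1$ where $|w|\le1$, and $\vartheta\le|w|$ elsewhere.

Lemma \ref{l:mv} and \eqref{e:long} now give $|w|\le(R+|x|)^C\|w\|_4$ on $\Sigma$, and so $\|w\|_8\le R^C\|w\|_4$. By H\"older's inequality, $\|w\|_4\le E^{1/3}\|w\|_8^{2/3}$, so $\|w\|_4\le R^CE$. Next integrate \eqref{e:w2} against a weight $W=(R^2+|x|^2)^q$. We conclude that
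\begin{equation}\label{e:nc}
v\text{ is moderate on }\Sigma,\qquad\int W\vartheta^2\le R^CE^2\quad\text{for every moderate }W.
\end{equation}

\subsection{Comparison with the cylinder}

Write $\cL_\cC$ for the drift Laplacian of $\cC$ and $[g]$ for the Gaussian average of $g$ over $\cC$. The eigenvalues of $-\cL_\cC$ are $i(i+k-1)/(2k)+l/2$ with integers $i,l\ge0$, or just $l/2$ when $k=0$. Distinct eigenvalues differ by at least $1/(2n)$.

Let $\cJ$ be the kernel of $\cL_\cC+\omega$, regarded as a space of polynomials. For $k\ge1$ it is spanned by the $y_iz_l$ and the $z_iz_l-2\delta_{il}$. For $k=0$ it is spanned by the $z_l$. Let $P$ be the orthogonal projection of $L^2(\cC)$ onto $\cJ$.

Call a sequence of smooth functions $g$ on $\RR^{n+1}$ \emph{admissible} if $g$, $Dg$ and $D^2g$ are moderate. The polynomials just listed are orthogonal, have norm at least one, and number at most $(n+1)^2$. So an element of $\cJ$ with norm at most $R^C$ is admissible.

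\begin{Lem}\label{l:weak}
If $g$ is admissible, then $\int g\approx\lambda[g]$ and $\int vg\approx\int v\,Pg$.
\end{Lem}

\begin{proof}
Let $(b,\bar g)$ be either $(0,g-[g])$ or $(\omega,g-Pg)$. Solve $(\cL_\cC+b)\Psi=\bar g$ on $\cC$, with $\Psi$ orthogonal to the kernel. We first show that $\Psi$ and its first two derivatives are moderate.

Let $X$ be a product of at most two of the vector fields $\partial_{z_l}$ and $y_i\partial_{y_{i'}}-y_{i'}\partial_{y_i}$, and let $b'$ be $b$ minus half the number of factors of the first kind. Then $(\cL_\cC+b')X\Psi=X\bar g$. Since $X$ maps eigenspaces to eigenspaces, $X\Psi$ is orthogonal to the kernel of $\cL_\cC+b'$. Hence $[(X\Psi)^2]\le4n^2[(X\bar g)^2]\le R^C$. Now write
\[
X\Psi=\e^{b't}\e^{t\cL_\cC}X\Psi-\int_0^t\e^{b't'}\e^{t'\cL_\cC}X\bar g\,dt'
\]
and evaluate at $x$ with $\e^{t/2}=(R+|x|)^2$. The heat kernel of $\cC$ is the product of Mehler's kernel and the heat kernel of $\SS^k$. The $i$-th eigenspace of $\SS^k$ has dimension at most $(k+1)^i$ and eigenvalue at least $i/2$. So, for this $t$, the kernel based at $x$ has universally bounded $L^2$ norm, and the first term is moderate. The second is moderate because the semigroup preserves moderate functions, uniformly in time. This proves the claim.

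Extend $\Psi$ to be constant in $r$, and cut it off so that it is unchanged for $r\ge1$ and vanishes for $r\le\frac12$. When $k=0$, extend it to be constant in $y$. The extension is admissible, and on $\Sigma$
\begin{equation}\label{e:err}
|(\cL+b)\Psi-\bar g|\le(|w|+\vartheta)(R+|x|)^C .
\end{equation}
Indeed, replacing $T_x\Sigma$ by the hyperplane orthogonal to the $y$ direction changes $\cL\Psi$ by at most $C\vartheta|D^2\Psi|$. Where $|w|\le1$, we may then move $x$ to the nearest point of $\cC$. This changes the coefficient $2k/r^2$ of the spherical Laplacian by at most $|w|$, and changes $\bar g$ by $|w|$ times a moderate function. Where $|w|>1$, \eqref{e:err} is trivial.

By \eqref{e:nc}, the right side of \eqref{e:err} has negligible integral against any moderate function. For $b=0$ this gives $\int\bar g\approx\int\cL\Psi=0$. For $b=\omega$ it gives $\int v\bar g\approx\int\Psi\,(\cL+\omega)v$. The last integral is negligible by \eqref{e:nc}, because $|(\cL+\omega)v|\le2\vartheta^2/E$.
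\end{proof}

\subsection{Approximation by a Jacobi field}

Define $J\in\cJ$ by requiring $\lambda[JQ]=\int vQ$ for all $Q\in\cJ$. Then $J$ is admissible. By \eqref{e:rot}, $J=0$ if $k=0$, and otherwise
\[
J=\ip{Mz,z}-2\tr M
\]
for a symmetric matrix $M$. Put $f=v-J$. For admissible $g$, Lemma \ref{l:weak} gives $\int vg\approx\lambda[J\,Pg]=\lambda[Jg]\approx\int Jg$. That is,
\begin{equation}\label{e:fweak}
\int fg\approx0 .
\end{equation}

\begin{Lem}\label{l:strong}
For every moderate $W\geq0$, the integral $\int W(f^2+|\nabla f|^2)$ is negligible.
\end{Lem}

\begin{proof}
We may take $W=(R^2+|x|^2)^q$, with $q$ so large that $|f|\le W$ on $\Sigma$. Note that $|\cL f|$ is at most a moderate function plus $2\vartheta^2/E$. Applying Lemma \ref{l:mv} to $W+f$ and $W-f$ gives
\[
|f-G_tf|\le G_tW-W+\int_0^tG_{t'}\big(|\cL W|+|\cL f|\big)\,dt'
\]
on $\Sigma$. Integrate this, using the symmetry of the kernel. Since $0\le G_t1-1\le1$, (b) and \eqref{e:nc} yield
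\[
\|f-G_tf\|_1\le\int W\,(G_t1-1)+R^Ct\le R^C(t+\eps)^{1/2}.
\]
By \eqref{e:mom}, $G_tf$ is moderate uniformly in $t$. The Cauchy--Schwarz inequality therefore gives
\[
\int f^2\le\int f\,G_tf+R^C(t+\eps)^{1/4},
\]
with $C$ independent of $t$.

Take $t=R^{-p}$ for a fixed $p$. Differentiating the kernel and using \eqref{e:mom} shows that $G_tf$ is admissible. So $\int fG_tf$ is negligible by \eqref{e:fweak}. As $p$ is arbitrary, $\|f\|_2$ is negligible. Since $f$ is moderate, $\int Wf^2$ is negligible too. Finally,
\[
\int W|\nabla f|^2=-\int Wf\,\cL f+\tfrac12\int f^2\cL W ,
\]
and both terms are negligible, by the bound on $\cL f$ and \eqref{e:nc}.
\end{proof}

\subsection{The obstruction}

Since $\|v\|_2=1$, Lemmas \ref{l:weak} and \ref{l:strong} give $\lambda[J^2]\approx1$. When $k=0$ this contradicts $J=0$. So $k\ge1$. On $\cC$, the variable $z$ is Gaussian with covariance $2I$, and hence
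\begin{equation}\label{e:M}
8\lambda|M|^2\approx1 .
\end{equation}

The $z$ component of $\nabla v$ is $(\nabla v)_z=-2\ip{y,\nn}\nn_z/E$, and $\ip{y,\nn}^2=2k+w-r^2\vartheta^2$. Therefore
\[
\frac{8k}{E^2}\,|\nn_z|^2=|(\nabla v)_z|^2+|\nabla v|^2|\nn_z|^2-\frac{4v}{E}\,|\nn_z|^2 .
\]
We have $|\nabla v|^2|\nn_z|^2\le2|\nabla f|^2+2|DJ|^2\vartheta^2$ and $|(\nabla v)_z-2Mz|\le|\nabla f|+|DJ|\vartheta$. So \eqref{e:nc} and Lemma \ref{l:strong} give, for every moderate $Q$,
\begin{equation}\label{e:nz}
\frac{2k}{E^2}\int Q\,|\nn_z|^2\approx\int Q\,|Mz|^2 .
\end{equation}

Take $Q=|x|^2-2n$. On any shrinker $(\cL+1)Q=0$, so \eqref{e:w} gives the exact identity
\[
2\int Q\,|\nn_z|^2=\int Q\,(\cL+1)w=0 .
\]
On $\cC$ we have $Q=|z|^2-2(n-k)$. Thus \eqref{e:nz} and Lemma \ref{l:weak} give
\[
0\approx\lambda\big[Q\,|Mz|^2\big]=8\lambda|M|^2 .
\]
This contradicts \eqref{e:M}. Hence $E=0$ for large $j$.\qed

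\section{Proof of Theorem \ref{t:sharp}}

\subsection{Angenent's torus}

The torus of \cite{An} is obtained by rotating a closed curve in the half-plane $\{(z,r):r>0\}$ about the $z$ axis. The curve is symmetric under $z\mapsto-z$ and strictly convex; see \cite[Theorem 2.6]{P} or \cite[Proposition 3.2]{PW}. So its half in $z\ge0$ is a concave graph $z=f(r)$ over an interval $[r_0,r_1]$. We must bound $r_0$ from below.

Put $r_*=\sqrt{2(n-1)}$, $m=r^{n-1}\e^{-r^2/4}$ and $b=m'/m$. Then $b(r_*)=0$, $b\ge r_*-r$ and $b'\le-\frac12$. The angle $\alpha=\arctan f'$ decreases from $\pi/2$ to $-\pi/2$. With a dot denoting the arclength derivative, the shrinker equation takes the equivalent forms
\[
\dot\alpha=-b\sin\alpha-\tfrac12f\cos\alpha,\qquad
\frac{f''}{1+(f')^2}=-bf'-\tfrac12f,\qquad
(m\sin\alpha)'=-\tfrac12mf\cos\alpha .
\]
The first gives $b(r_1)\le0$, so $r_1\ge r_*$.

Suppose that $r_0=r_*-s$ with $s>3$. On an interval where $f$ is monotone and $bf'\ge0$, we have $f''\le-f/2$. By Sturm comparison, such an interval has length at most $\pi/\sqrt2<3$. Hence $f$ reaches its maximum before $r_0+3$, and $r_1\le r_*+3$. In particular $m(r_1)\ge\e^{-9/2}m(r_*)$.

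While $f$ increases, $d\alpha/dz\le-b\le-(s-3)$. So $\max f\le\pi/(2s-6)$. Integrating the third equation gives
\[
\e^{-9/2}m(r_*)\le m(r_0)+m(r_1)\le\tfrac12\max f\int_0^\infty m\,dr\le\frac{\pi^{3/2}}{2s-6}\,m(r_*).
\]
Thus $s$ is bounded by a universal constant, which proves (1).

\subsection{Quadratic cones}

Let $\Sigma$ be the cone over a minimal product of two spheres in the unit sphere of $\RR^{n+1}$, with $n$ large. It is a shrinker, singular only at $0$, with $|A|^2=(n-1)/r^2$, where $r=|x|$. Let $\gamma$ be the smaller root of $\gamma(n-2-\gamma)=n-1$. Then $\beta=(\gamma-1)/2=(1+o(1))/n$, and
\[
L\,r^{-\gamma}=(1+\beta)\,r^{-\gamma}.
\]
So $L\le1+2/n$ on the whole smooth part. This is the second claim in (2).

For the first, put $t=r^2/4$ and $N=n/2-\gamma$. The function $U=r^{-\gamma}g(t)$ solves $LU=U$ when $tg''+(N-t)g'+\beta g=0$. One solution is Kummer's function
\[
g(t)=1-\beta\sum_{i\ge1}\frac{(1-\beta)_{i-1}}{i!}\,\frac{t^i}{(N)_i}\ \ge\ 1-\beta\sum_{i\ge1}\frac1i\,\frac{t^i}{(N)_i},
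\]
where $(N)_i=N(N+1)\cdots(N+i-1)$.

Let $R=\sqrt{2n}+\sqrt{\log n}$ and write $R^2/4=N+d$, so that $d^2=(1+o(1))\frac n2\log n$. For $t\le N+d$,
\[
\frac{t^i}{(N)_i}\le\prod_{0\le l<d}\frac{N+d}{N+l}\le\e^{(d+1)^2/2N}=n^{1/2+o(1)},
\]
and these quotients at least halve at each step once $i\ge2n$. The sum is therefore at most $n^{1/2+o(1)}$, and $g>0$. So $U$ is a positive solution of $LU=U$ on $\Sigma^\circ$, and $(\dagger)$ holds in $B_R$. As $\Sigma$ is not a generalized cylinder, this proves (2).\qed

\end{document}
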